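\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\intr}{int}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{The groups that satisfy a ratio ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which countable groups contain a sequence of finite sets along which Hopf's ratio ergodic theorem holds. They are the groups whose finitely generated subgroups have polynomial growth of uniformly bounded degree, and they are also the groups exhausted by an increasing sequence with the Besicovitch covering property. Nothing is assumed about the averaging sets. Thus a finitely generated group satisfies a ratio ergodic theorem if and only if it is virtually nilpotent.

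For an individual sequence, in contrast, we show that the ratio ergodic theorem does not imply the Besicovitch property, even after thickening the sets on the left.
\end{abstract}

\section{Introduction}

Consider a measure-preserving left action $\{T^g\}$ of a countable group $G$ on a standard $\sigma$-finite measure space $(X,\mu)$. For finite $F\subseteq G$ put
\[
S_F\varphi=\sum_{g\in F}\varphi\circ T^g,\qquad R_F(\varphi,\psi)=\frac{S_F\varphi}{S_F\psi}.
\]
As in \cite{H13}, the \emph{ratio ergodic theorem holds along} a sequence $\{F_n\}$ of finite sets if
\[
R_{F_n}(\varphi,\psi)\to\frac{\int\varphi\,d\mu}{\int\psi\,d\mu}\qquad\mu\text{-a.e.}
\]
whenever the action is ergodic, $\mu$ is non-atomic (finite or infinite), and $\varphi,\psi\in L^1(\mu)$ with $\int\psi\,d\mu\ne0$. The sequence is \emph{Besicovitch} if for some $C$, every finite $A\subseteq G$ and every choice of indices $n(a)$, $a\in A$, there is an $A'\subseteq A$ with
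\[
1_A\le\sum_{a\in A'}1_{F_{n(a)}a}\le C .
\]

Hopf's theorem \cite{Hopf} is the case of intervals in $\mathbb Z$. It was extended to $\mathbb Z^d$ by Feldman \cite{Fe}, under a conservativity assumption, and by Hochman \cite{H10} in general. In the opposite direction, Hochman \cite{H13} considered sequences that are \emph{almost central}, meaning that for each $g$ there is a finite $E$ with $F_ng\subseteq EF_n$ for all $n$. His main theorem says that if the ratio ergodic theorem holds along such a sequence, then $\{EF_n\}$ is Besicovitch for some finite $E$. He deduced that no sequence works in $\bigoplus_{n\ge1}\mathbb Z$, and that no sequence of standard word balls works in the Heisenberg group or in a non-abelian free group. He left open whether other sequences work in the latter groups, and whether the Besicovitch property is necessary in general.

Jarrett \cite{Ja} then found a good sequence in each Heisenberg group, using a metric that Le Donne and Rigot had shown to be Besicovitch. He asked which groups have a good sequence, and singled out $\mathbb Q^d$ and the abelian groups of finite rank. To our knowledge the problem has also remained open for free groups and for nilpotent groups of step at least three. In those steps stratified Lie groups have no homogeneous Besicovitch metric \cite{LR}. Our main result settles the problem for all countable groups.

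\begin{thm}\label{thm:main}
For a countable group $G$ the following are equivalent.
\begin{enumerate}
\item[(a)] The ratio ergodic theorem holds along some sequence of finite subsets of $G$.
\item[(b)] $G$ is the union of an increasing Besicovitch sequence of finite sets.
\item[(c)] There is a $k$ such that every finitely generated subgroup of $G$ is virtually nilpotent of Hirsch length at most $k$.
\end{enumerate}
\end{thm}

By the theorems of Gromov and Bass--Guivarc'h, (c) says that the finitely generated subgroups have polynomial growth of bounded degree. So the ratio ergodic theorem fails along \emph{every} sequence in non-amenable groups, in lamplighter groups, and in groups of intermediate growth. The implication (a)$\Rightarrow$(b) is a group-level form of Hochman's theorem with no hypothesis on the sequence.

The positive half of Theorem \ref{thm:main} holds for non-singular actions. For these write $\widehat T^g\varphi=(\varphi\circ T^g)\,\frac{d\mu\circ T^g}{d\mu}$, and define $S_F$ and $R_F$ with $\widehat T^g\varphi$ in place of $\varphi\circ T^g$.

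\begin{thm}\label{thm:positive}
If $G$ satisfies (c), then it is the union of an increasing Besicovitch F\o lner sequence $\{F_n\}$ with the following property. For every non-singular action and all $\varphi,\psi\in L^1(\mu)$ with $\psi>0$,
\begin{equation}\label{eq:limit}
R_{F_n}(\varphi,\psi)\to\mathbb E_\nu(\varphi/\psi\mid\mathcal I)\qquad\mu\text{-a.e.},
\end{equation}
where $d\nu=\psi\,d\mu$ and $\mathcal I$ is the $\sigma$-algebra of invariant sets.
\end{thm}

For an ergodic action the limit is $\int\varphi/\int\psi$, and dividing two such limits gives (a). This covers $\mathbb Q^d$ and all finitely generated groups of polynomial growth. For the latter, \cite{H13} obtained convergence along word balls, but only in density. Our sets are not word balls, and by \cite{H13} they cannot be in general. Other substitutes for the ratio ergodic theorem, in which the sets depend on an auxiliary random point or on the action, appear in \cite{BN,Da}.

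Finally, Hochman's question about individual sequences has a negative answer, and almost centrality cannot be removed from his theorem.

\begin{thm}\label{thm:example}
There is a countable group exhausted by an increasing sequence of finite symmetric sets $F_n$, along which the ratio ergodic theorem holds, such that $\{EF_n\}$ is not Besicovitch for any finite $E$.
\end{thm}

Section \ref{sec:nec} shows that each of (a) and (b) implies (c). Theorem \ref{thm:positive}, which gives the converses, is proved in Section \ref{sec:suf}, and Theorem \ref{thm:example} in Section \ref{sec:ex}.

\section{Polynomial growth is necessary}\label{sec:nec}

Finite groups satisfy (c), so in this section $G$ is infinite. The proof of (a)$\Rightarrow$(c) has three steps, each using a different action. We show that $G$ is amenable, then that a fixed proportion of $F_n$ lies in a coset of a virtually nilpotent subgroup, and finally that these subgroups have a limit of finite index.

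\subsection{Combinatorial preliminaries}

Let $\cN_k$ be the class of finitely generated virtually nilpotent groups of Hirsch length at most $k$. A \emph{$k$-coset} is a left or right coset of a subgroup in $\cN_k$. Inverses and two-sided translates of $k$-cosets are $k$-cosets. Subsets of $G$ \emph{converge} if their indicator functions converge pointwise. Every sequence of subsets has a convergent subsequence, and a limit of subgroups is a subgroup.

\begin{lem}\label{lem:limit}
If subgroups $H_n\in\cN_k$ converge to a subgroup $H$ of finite index in $G$, then (c) holds.
\end{lem}
\begin{proof}
Let $L\le G$ be finitely generated. Then $L\cap H$ has finite index in $L$, so it is finitely generated and lies in $H_n$ for large $n$. Hence $L\in\cN_k$.
\end{proof}

The \emph{energy} of a finite set is $\cE(A)=\|1_A*1_{A^{-1}}\|_2^2$, the number of solutions of $ab^{-1}=cd^{-1}$ in $A$. It is unchanged by inversion and by left and right translation. Since $\|1_A*1_B\|_2^2=\langle1_{A^{-1}}*1_A,1_B*1_{B^{-1}}\rangle$, two applications of Cauchy--Schwarz give
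\begin{equation}\label{eq:energy}
\#\{(a,b)\in A\times B: ab\in D\}\le\cE(A)^{1/4}\cE(B)^{1/4}|D|^{1/2}.
\end{equation}
We use two published results.

\begin{thm}[Tao; Breuillard, Green and Tao]\label{thm:BGT}
For every $\eta>0$ there is a $k$ such that, in any group, a non-empty finite set $A$ with $\cE(A)\ge\eta|A|^3$ has at least $|A|/k$ elements in one $k$-coset.
\end{thm}

Indeed, the non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Section 5]{Tao} gives $A'\subseteq A$ and $B'\subseteq A^{-1}$ such that $|A'|$, $|B'|$ and $|A'B'|$ are comparable to $|A|$, with constants depending on $\eta$. By \cite[Corollary 1.7]{BGT}, $A'$ is covered by $O_\eta(1)$ cosets of a subgroup which, modulo a finite normal subgroup, is nilpotent with $O_\eta(1)$ generators and step $O_\eta(1)$.

\begin{thm}[Alon, Krivelevich and Sudakov]\label{thm:AKS}
For every $M$ there is an $\eta>0$ such that the following holds for all large $d$. A finite graph with degrees at most $d$, in which each neighbourhood spans at most $\eta d^2$ edges, has an independent set containing at least an $M/d$ proportion of the vertices.
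\end{thm}

This follows from the bound $O(d/\log(1/\eta))$ on the chromatic number proved in \cite{AKS}.

\subsection{Actions from cocycles}

Let a countable group $\Delta$ act ergodically and essentially freely on a non-atomic standard probability space $(Y,m)$, preserving $m$. Let $c:\Delta\times Y\to G$ be a measurable cocycle, so $c(\delta\delta',y)=c(\delta,\delta'y)c(\delta',y)$. Assume that $c(\cdot,y)$ is finite-to-one for a.e.\ $y$. For $u:Y\times G\to[0,\infty]$ define
\[
\Sigma_Fu(y)=\sum_{\delta\in\Delta}\sum_{f\in F}u\big(\delta y,\,f\,c(\delta,y)^{-1}\big),\qquad
M_F(y)=\#\{\delta:c(\delta,y)\in F\}.
\]
Integrals over $Y\times G$ refer to the product of $m$ with counting measure.

\begin{lem}\label{lem:mackey}
If the ratio ergodic theorem holds along $\{F_n\}$, then $\Sigma_{F_n}u/M_{F_n}\to\int u$ a.e.\ for every integrable $u\ge0$. Moreover $M_{F_n}\to\infty$ a.e., and $|F_n|\to\infty$.
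\end{lem}
\begin{proof}
We use the Mackey range of $c$. The formulas $\delta(y,g)=(\delta y,g\,c(\delta,y)^{-1})$ and $T^h(y,g)=(y,hg)$ define commuting measure-preserving actions on $Y\times G$. Off a null set, each $\Delta$-orbit meets each $Y\times\{g\}$ in a finite set. An enumeration of $G$ and a Borel linear order on $Y$ therefore select one point from each orbit. These points form a fundamental domain $X$, which is non-atomic and $\sigma$-finite, and $T$ descends to a measure-preserving action on $X\cong(Y\times G)/\Delta$. This action is ergodic, because a set invariant under both groups has the form $A\times G$ with $A$ invariant under $\Delta$.

The function $\tilde u=\sum_\delta u\circ\delta$ descends to $X$, where its integral is $\int u$, and $S_F\tilde u(y,1)=\Sigma_Fu(y)$. For $u=1_{Y\times\{1\}}$ this sum is $M_F(y)$. The first claim follows.

For the others we use a device from \cite{H13}. Take $u=1_{A\times\{1\}}$ with $m(A)$ irrational. Fractions converging to an irrational number have denominators tending to infinity, so $M_{F_n}\to\infty$. The same reasoning, applied to $R_{F_n}(1_A,1)$ in a Bernoulli action of $G$, gives $|F_n|\to\infty$.
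\end{proof}

\subsection{Non-amenable groups}

\begin{prop}\label{prop:amenable}
If the ratio ergodic theorem holds along some $\{F_n\}$, then $G$ is amenable.
\end{prop}
\begin{proof}
For $p:G\to[0,\infty]$ let $\|p\|$ be the norm of convolution by $p$ on $\ell^2(G)$. It is monotone in $p$ and dominates $\sup p$. For a non-empty finite set $F$ let
\[
\kappa(F)=\max\{\|p\|^{-1}:p\text{ a probability measure on }F\}.
\]
Restricting to $F$ and normalizing shows that
\begin{equation}\label{eq:kappa}
\sum_{g\in F}\tau(g)\le\kappa(F)\|\tau\|\qquad\text{for every }\tau\ge0.
\end{equation}

Suppose we are given finitely supported probability measures $p_1,p_2,\dots$ on $G$ and integers $N_k\ge2$ with
\begin{equation}\label{eq:subcrit}
\sum_kN_k\|p_k\|^2\le\tfrac12 .
\end{equation}
From these we build a tree-indexed random walk. Let $\Delta$ be the free product of cyclic groups $C_k$ of order $N_k$, and let $Y$ be the Bernoulli shift of $\Delta$ with base $\prod_k(G,p_k)$. It carries functions $\xi_k:Y\to G$ such that the variables $\xi_k(\delta y)$, for $k\ge1$ and $\delta\in\Delta$, are independent with laws $p_k$. No $p_k$ is a point mass, so $Y$ is non-atomic and the action is essentially free and ergodic. Set
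\[
c(s,y)=\xi_k(sy)^{-1}\xi_k(y)\qquad(s\in C_k).
\]
This is a cocycle on each free factor, so it extends to $\Delta$.

Let $\delta=s_l\cdots s_1$ be a reduced word with $s_i\in C_{k_i}$. Then $c(\delta,y)$ is a product of $2l$ distinct variables of the independent family or their inverses. Its law is $\check p_{k_l}*p_{k_l}*\dots*\check p_{k_1}*p_{k_1}$, where $\check p(g)=p(g^{-1})$. Hence $\tau(g)=\int M_{\{g\}}\,dm$ satisfies
\[
\|\tau\|\le\sum_{l\ge0}\Big(\sum_kN_k\|p_k\|^2\Big)^l\le2 .
\]
In particular $c(\cdot,y)$ is a.e.\ finite-to-one, and by \eqref{eq:kappa},
\begin{equation}\label{eq:count}
\int M_F\,dm\le2\kappa(F).
\end{equation}

Now assume that $G$ is not amenable. Kesten's criterion \cite{Ke} gives a finitely supported probability measure of norm less than $1$. Its convolution powers provide $p_k$ satisfying \eqref{eq:subcrit} with $N_k=2$. Lemma \ref{lem:mackey}, Fatou's lemma and \eqref{eq:count} then show that $\kappa(F_n)\to\infty$.

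Choose $n_1<n_2<\cdots$ with $\kappa_k:=\kappa(F_{n_k})\ge32^k$. Run the construction again, with $p_k$ the measure attaining $\kappa_k$ and $N_k=\lfloor4^{-k}\kappa_k^2\rfloor$; these satisfy \eqref{eq:subcrit}. By \eqref{eq:count} and Borel--Cantelli, a.e.\ $y$ has $M_{F_{n_k}}(y)\le2^k\kappa_k$ for large $k$. Let $u_k$ be the indicator of the graph of $\xi_k$, so $\int u_k=1$. For each $s\in C_k$ we have $\xi_k(sy)c(s,y)=\xi_k(y)\in F_{n_k}$, and therefore $\Sigma_{F_{n_k}}u_k\ge N_k$. The integrable function $u=\sum2^{-k}u_k$ thus satisfies, a.e.\ and for large $k$,
\[
\frac{\Sigma_{F_{n_k}}u}{M_{F_{n_k}}}\ge\frac{N_k}{4^k\kappa_k}\ge\frac{\kappa_k}{2\cdot16^k}\ge2^{k-1}.
\]
This contradicts Lemma \ref{lem:mackey}.
\end{proof}

\subsection{Amenable groups}

The next construction is a cutting and stacking argument, like that of \cite{H13}. There the large values of $\varphi$ are put on one set that all copies of the previous stack can see, and this is what requires almost centrality. We put them on a random set instead, and use Theorem \ref{thm:AKS} to place the copies.

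\begin{prop}\label{prop:energy}
If $G$ is amenable and the ratio ergodic theorem holds along $\{F_n\}$, then $\liminf\cE(F_n)/|F_n|^3>0$.
\end{prop}
\begin{proof}
Otherwise, pass to a subsequence along which the ratio tends to $0$. Recall that $|F_n|\to\infty$. We choose $n_1<n_2<\cdots$ and finite sets $\Gamma_k,Z_k\subseteq G$ with $|\Gamma_k|\ge2$. Writing $E_k=\Gamma_1\cdots\Gamma_k$ and $K_k=\{1\}\cup\bigcup_{j\le k}(F_{n_j}\cup F_{n_j}^{-1})$, with $E_0=K_0=\{1\}$, we require:
\begin{enumerate}
\item[(i)] $K_kE_{k-1}\gamma\cap E_{k-1}\gamma'=\emptyset$ for distinct $\gamma,\gamma'\in\Gamma_k$;
\item[(ii)] $|Z_k|\le4^{-k}|\Gamma_k|$, and $F_{n_k}x\cap Z_k\ne\emptyset$ for at least half of the $x\in E_k$.
\end{enumerate}

At stage $k$ let $E=E_{k-1}$ and $F=F_n$ with $n$ large, and put
\[
D=E^{-1}(F\cup F^{-1}\cup K_{k-1})E .
\]
This symmetric set is a union of $2|E|^2$ two-sided translates of $F^{\pm1}$ and a set independent of $n$. So $|D|\le d:=3|E|^2|F|$, and \eqref{eq:energy} gives
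\[
\#\{(a,b)\in D\times D:ab\in D\}=O\big(\cE(F)^{1/2}|F|^{1/2}+|F|\big)=o(d^2)\qquad(n\to\infty).
\]
By amenability there is a non-empty finite $U$ with $|FEU|\le2|U|$; note that $|U|\ge|F|/2$. Join distinct $\gamma,\gamma'\in U$ if $\gamma'\gamma^{-1}\in D$. Degrees are at most $d$ and neighbourhoods span $o(d^2)$ edges. For a large enough $n=n_k$, Theorem \ref{thm:AKS} gives an independent set $\Gamma_k$ with
\[
|\Gamma_k|\ge4^{k+1}|U|/|F|\ge2 .
\]
Independence is exactly (i). Next sample $\lceil|FEU|/|F|\rceil\le4|U|/|F|$ independent uniform points of $FEU$. For each $x\in E\Gamma_k$, the set $Fx$ is missed with probability at most $1/e$. Hence some outcome $Z_k$ satisfies (ii).

Let $Y=\prod\Gamma_k$ with the product of the uniform measures, and let $\Delta=\bigoplus\mathbb Z/|\Gamma_k|\mathbb Z$ act by cyclically permuting each coordinate. For $y'=\delta y$ set
\[
c(\delta,y)=(y'_1\cdots y'_l)(y_1\cdots y_l)^{-1}\qquad(l\text{ large}).
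\]
If $y$ and $y'$ last differ in coordinate $l$, then $c(\delta,y)\notin K_l$ by (i). Thus $c(\cdot,y)$ is injective, $y_1\cdots y_k$ is uniformly distributed on $E_k$, and
\[
M_{F_{n_k}}\le|\Gamma_1|\cdots|\Gamma_{k-1}|=|E_{k-1}|.
\]
Put $u_k(y,g)=|\Gamma_k|^{-1}1_{Z_k}(gy_1\cdots y_k)$, so that $\int u_k\le4^{-k}$. Summing only over the $|E_k|$ elements $\delta$ supported on the first $k$ coordinates,
\[
\Sigma_{F_{n_k}}u_k(y)\ge|E_{k-1}|\cdot|F_{n_k}y_1\cdots y_k\cap Z_k| .
\]
For the integrable function $u=\sum2^ku_k$, (ii) now gives $\Sigma_{F_{n_k}}u/M_{F_{n_k}}\ge2^k$ on a set of measure at least $1/2$. The set of points for which this happens infinitely often also has measure at least $1/2$, contradicting Lemma \ref{lem:mackey}.
\end{proof}

\subsection{Subgroups of infinite index}

This step uses only probability-preserving actions.

\begin{prop}\label{prop:cosets}
Suppose that the ratio ergodic theorem holds along $\{F_n\}$, and that $|F_n\cap H_ny_n|\ge\alpha|F_n|$, where $\alpha>0$, $y_n\in G$, and the subgroups $H_n$ converge to $H$. Then one of $H,H_1,H_2,\dots$ has finite index.
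\end{prop}
\begin{proof}
Assume that all have infinite index. If $I$ is a countable right $G$-set with no finite orbit, then the action $(T^gx)(i)=x(ig)$ on $[0,1]^I$ with product Lebesgue measure is ergodic. For a subgroup $L$ let $\theta(F,L)$ be the probability that $Lf=Lf'$, for independent uniform $f,f'\in F$. On $[0,1]^{L\backslash G}$, the average over $F$ of the function $x\mapsto x(L)$ has variance $\theta(F,L)/12$. By bounded convergence, $\theta(F_n,L)\to0$ whenever $L$ has infinite index.

Divide $\mathbb N$ into consecutive blocks $I_l$ of sizes $q_l=4^l$, and for $j\in I_l$ let $\eps_j=\alpha^2q_l^{-q_l-1}/40$. Passing to a subsequence, we may assume that
\begin{equation}\label{eq:orth}
\theta(F_j,H_i)\le\eps_j\qquad\text{for all }i\ne j.
\end{equation}
To arrange this, take the $j$-th term so far out that $\theta(F_j,L)\le\eps_j$ for $L=H,H_1,\dots,H_{j-1}$, and that $H_j$ agrees with $H$ on $F_iF_i^{-1}$ for all $i<j$.

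Let $X=\prod_i[0,1]^{H_i\backslash G}$, an ergodic system with points $x=(x_i)$. Fix $l$, write $q=q_l$, and define
\[
\chi_i(x)=q\,1_{\{x_i(H_i)<1/q\}}\quad(i\in I_l),\qquad\varphi_l=\prod_{i\in I_l}\chi_i .
\]
Then $\int\varphi_l=1$. For $j\in I_l$ let $F_j'=F_j\cap H_jy_j$. Since $\chi_j\circ T^f=\chi_j\circ T^{y_j}$ for $f\in F'_j$,
\[
\frac{S_{F_j}\varphi_l}{|F_j|}\ge\alpha\,(\chi_j\circ T^{y_j})\,W_j,\qquad
W_j=\frac1{|F_j'|}\sum_{f\in F'_j}\ \prod_{i\in I_l\setminus\{j\}}\chi_i\circ T^f .
\]
The summands in $W_j$ have mean $1$ and second moment $q^{q-1}$. Those indexed by $f$ and $f'$ are independent unless $H_if=H_if'$ for some $i\in I_l\setminus\{j\}$. By \eqref{eq:orth}, $W_j$ has variance at most $q^q\eps_j/\alpha^2=1/(40q)$. Chebyshev's inequality shows that with probability at least $9/10$, $W_j\ge1/2$ for all $j\in I_l$.

On the other hand, the $q$ events $\{\chi_j\circ T^{y_j}=q\}$ are independent and have probability $1/q$, so one of them occurs with probability at least $1-1/e$. Hence
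\[
\max_{j\in I_l}R_{F_j}(\varphi_l,1)\ge\alpha4^l/2
\]
with probability at least $1/2$. For $\varphi=\sum2^{-l}\varphi_l\in L^1$, the sequence $R_{F_j}(\varphi,1)$ is therefore unbounded on a set of measure at least $1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(c)]
By Propositions \ref{prop:amenable} and \ref{prop:energy} and Theorem \ref{thm:BGT}, there is a $k$ such that, for large $n$, $|F_n\cap H_ny_n|\ge|F_n|/k$ for some $H_n\in\cN_k$ and $y_n\in G$. Pass to a subsequence with $H_n\to H$. By Proposition \ref{prop:cosets}, either $H$ or some $H_n$ has finite index. Apply Lemma \ref{lem:limit}, in the second case to a constant sequence.
\end{proof}

\subsection{Besicovitch sequences}

Call a set \emph{$k$-small} if it is covered by $k$ sets, each a $k$-coset.

\begin{lem}\label{lem:small}
For every integer $C\ge1$ there is a $k$ with the following property. Let $F\ni1$ be finite, let $D=F\cup F^{-1}$, and suppose that any $C+1$ elements of $F$ include distinct $a,b$ with $a^{-1}b\in D$. Then $F$ is $k$-small.
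\end{lem}
\begin{proof}
Let $Y$ be symmetric and $k_0$-small, with $A=F\setminus Y\neq\emptyset$. We claim that there is a symmetric $Y^*\supseteq Y$, which is $k^*$-small for some $k^*=k^*(k_0,C)$, such that
\begin{equation}\label{eq:avoid}
|A\cap bD|<|A|/C\qquad\text{for all }b\notin Y^*.
\end{equation}

By Tur\'an's theorem, at least $|A|^2/C$ pairs $(a,b)\in A\times A$, counting the diagonal, have $a^{-1}b\in D\subseteq Y\cup A\cup A^{-1}$. If half of these have $a^{-1}b\in Y$, then some translate $aY$ contains $|A|/2C$ elements of $A$. If not, \eqref{eq:energy} gives $\cE(A)\ge|A|^3/8C^2$, and Theorem \ref{thm:BGT} applies. In both cases, adding the set so found and its inverse to $Y$ removes a proportion of $F\setminus Y$ bounded below in terms of $C$. Put $\eps=1/4C$. After boundedly many repetitions we have a symmetric $Y'\supseteq Y$ with $|D\setminus Y'|\le2\eps|A|$, and $Y'\subseteq\bigcup_{i\le k'}y_iH_i$ with $H_i\in\cN_{k'}$ and $k'=k'(k_0,C)$.

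If $|A\cap bY'|\ge\eps|A|$, then for some $i$ the coset $by_iH_i$ contains at least $\eps|A|/k'$ elements of $A$. At most $k'/\eps$ left cosets of $H_i$ do so. Hence all such $b$ lie in a union of at most $(k')^2/\eps$ sets, each a $k'$-coset. Add these and their inverses to $Y'$ to get $Y^*$. For $b\notin Y^*$ we have $|A\cap bD|<3\eps|A|$, which proves the claim.

Start from $Y_0=\emptyset$ and put $Y_{i+1}=Y_i^*$ and $A_i=F\setminus Y_i$. If $A_i=\emptyset$ for some $i\le C$, we are done. Otherwise, \eqref{eq:avoid} lets us choose $a_C,a_{C-1},\dots,a_0$ in turn with $a_i\in A_i\setminus\bigcup_{j>i}a_jD$. These elements violate the hypothesis.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(c)]
Let $F_n\uparrow G$ be Besicovitch with integer constant $C$. Taking $A$ to be a singleton in the definition shows that $1\in F_n$. For distinct $a_0,\dots,a_C\in F_n$, all the sets $F_na_i^{-1}$ contain $1$, so a proper subfamily covers the points $a_i^{-1}$. Thus $a_i^{-1}a_j\in F_n$ for some $i\ne j$. By Lemma \ref{lem:small}, $F_n\subseteq\bigcup_{i\le k}H_{n,i}y_{n,i}$ with $H_{n,i}\in\cN_k$ and $k$ independent of $n$.

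Along a subsequence, each $H_{n,i}$ converges to a subgroup $H_i$, and $H_{n,i}y_{n,i}$ converges to a coset of $H_i$ or to $\emptyset$. The limits cover $G$. By Neumann's lemma \cite{Ne}, if finitely many cosets cover a group then one of the subgroups has finite index. Now apply Lemma \ref{lem:limit}.
\end{proof}

\section{Groups of bounded polynomial growth}\label{sec:suf}

We prove Theorem \ref{thm:positive} by way of a single covering property, which yields both convergence on a dense subspace and the maximal inequality. A \emph{thickening} is a finite symmetric subset of $G$ containing $1$.

\begin{defn}\label{def:stable}
An increasing sequence of finite sets $F_n\ni1$ is \emph{stably Besicovitch} if there is an integer $C$ such that every thickening $K$ has an index $m(K)$ with the following property. If $n_1\ge\dots\ge n_{C+1}\ge m(K)$ and $h_i\in KF_{n_i}$, then $Kh_j^{-1}h_i\subseteq F_{n_i}$ for some $i<j$.
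\end{defn}

Putting $h_i=ya_i^{-1}$, the condition reads: if the sets $KF_{n_i}a_i$ have a common point $y$, then $Ka_j\subseteq F_{n_i}a_i$ for some $i<j$. It is essential that $C$ does not depend on $K$. We discard finitely many terms so that $m(\{1\})=1$.

Following \cite{H13}, call a list of sets $F_{n_i}a_i$ \emph{incremental} if the $n_i$ are non-increasing and $a_j\notin F_{n_i}a_i$ for $i<j$. Such a list has multiplicity at most $C$. From any finite family $\{F_{n(a)}a\}_{a\in A}$, greedy selection in order of decreasing $n(a)$ extracts an incremental list covering $A$. So the sequence is Besicovitch, and Theorem \ref{thm:positive} follows from the next two results, since groups satisfying (c) are amenable.

\begin{thm}\label{thm:exist}
A group satisfying (c) is the union of a stably Besicovitch sequence.
\end{thm}

\begin{thm}\label{thm:conv}
A stably Besicovitch sequence in an amenable group is a F\o lner sequence, and satisfies \eqref{eq:limit} for every non-singular action.
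\end{thm}

\subsection{The averaging sequence}

We first map $G$, up to finite index, into a Lie group. We use the basic facts of Mal'cev's theory \cite[Chapter II]{Ra}. A finitely generated torsion-free nilpotent group is a lattice in a simply connected nilpotent Lie group. In such Lie groups roots are unique, and isomorphisms between lattices extend uniquely.

\begin{lem}\label{lem:structure}
If $G$ satisfies (c), there are a finite-index subgroup $G^0$, a simply connected nilpotent Lie group $N$, and a homomorphism $\pi:G^0\to N$ whose restriction to each finitely generated subgroup has finite kernel and discrete image.
\end{lem}
\begin{proof}
Choose a finitely generated torsion-free nilpotent $\Lambda\le G$ of maximal Hirsch length. It has finite index in every finitely generated subgroup containing it. Realize $\Lambda$ as a lattice in $N$. Conjugation by $g\in G$ is an isomorphism between finite-index subgroups of $\Lambda$, so it extends to an automorphism of $N$. This gives an action of $G$ on $N$, and hence on the rational span $V$ of the image of $\Lambda$ in $N/[N,N]$.

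Since $\Lambda$ acts trivially on $V$, every finitely generated subgroup of $G$ has finite image in $GL(V)$. Finite subgroups of $GL(V)$ have bounded order (Minkowski). So the kernel $G^0$ of the action on $V$ has finite index.

Let $\Lambda\le L\le G^0$ with $L$ finitely generated. Then $L$ acts trivially on each factor of the lower central series of $N$. Hence the normal core of $\Lambda$ in $L$ lies in a term of the upper central series of $L$. That term has finite index, so by Baer's theorem \cite[14.5.1]{Ro} some term of the lower central series of $L$ is finite. The torsion elements of $L$ therefore form a finite normal subgroup, and the quotient is torsion-free nilpotent and contains $\Lambda$ with finite index. Thus $\Lambda\hookrightarrow N$ extends to a homomorphism $L\to N$ with finite kernel and discrete image. By uniqueness of roots, these extensions agree for different $L$.
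\end{proof}

Identify $N$ with $\mathbb R^d$ by exponential coordinates adapted to a central series. Then $x^{-1}=-x$ and
\[
(xy)_k=x_k+y_k+\omega_k(x_1,\dots,x_{k-1},y_1,\dots,y_{k-1}),
\]
where the $\omega_k$ are polynomials, of degree at most $D\ge1$ say. The first $k$ coordinates form a quotient group $N_k$. For $x\in N_k$ let $\bar x$ be its image in $N_{k-1}$, and let $\|x\|=\sum|x_i|$. With $M=D+2$, define $Q_k$ on $N_k$ by
\[
Q_0=1,\qquad Q_k(x)=|x_k|+Q_{k-1}(\bar x)^M .
\]
Note that $Q_k(x)\ge1+\|x\|$. The large exponent makes a decrease in $Q_{k-1}$ outweigh the term $\omega_k$. The resulting function is not homogeneous for dilations of $N$ by automorphisms, so the obstruction of \cite{LR} does not apply.

\begin{lem}\label{lem:descent}
Fix $t\ge0$. Each $N_k$ can be partitioned into at most $4^k$ classes so that for every $\sigma$ there is a $\Phi$ with the following property. If $x,y$ lie in the same class, $\|y\|\le\sigma$ and $\|x\|\ge\Phi$, then
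\[
Q_k(uy^{-1}x)\le Q_k(vx)-1\qquad\text{whenever }\|u\|,\|v\|\le t .
\]
\end{lem}
\begin{proof}
For $k=0$ the statement is vacuous with $\Phi=1$. Assume it for $k-1$. Put $p=uy^{-1}x$, $q=vx$ and $s=\|\bar y\|$. Since $p=(uy^{-1}v^{-1})q$, there is a non-decreasing function $c$, depending on $t$, such that
\[
|p_k-(q_k-y_k)|\le c(s)(1+\|\bar q\|)^D .
\]
Therefore
\begin{equation}\label{eq:descent}
Q_k(p)-Q_k(q)\le|q_k-y_k|-|q_k|+\mathcal R,
\end{equation}
where $\mathcal R=c(s)(1+\|\bar q\|)^D+Q_{k-1}(\bar p)^M-Q_{k-1}(\bar q)^M$.

Suppose that $\bar x,\bar y$ lie in the same class. When $\|\bar x\|$ is large in terms of an upper bound for $s$, induction gives $Q_{k-1}(\bar p)\le Q_{k-1}(\bar q)-1$, and then
\[
\mathcal R\le c(s)(1+\|\bar q\|)^D-(1+\|\bar q\|)^{D+1}.
\]
So $\mathcal R\to-\infty$ as $\|\bar x\|\to\infty$, uniformly in $u,v$ and in bounded $s$. Also $\mathcal R$ is bounded when $s$ and $\|\bar x\|$ are. Hence there is a non-decreasing positive function $\Theta$ such that $\mathcal R\le\Theta(s)-1$ whenever $\bar x,\bar y$ lie in the same class.

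Classify $x\in N_k$ by three data: the class of $\bar x$, whether $x_k\ge0$, and whether $|x_k|\ge\Theta(\|\bar x\|)$. Let $x,y$ lie in the same class, with $\|y\|\le\sigma$. Choose $\rho=\rho(\sigma)$ so that $\mathcal R\le-\sigma-1$ when $\|\bar x\|\ge\rho$. In that case \eqref{eq:descent} gives the conclusion.

If $\|\bar x\|<\rho$, then $q_k-x_k$ is bounded in terms of $\rho$ and $t$. So for $\|x\|$ large in terms of $\sigma$, we have $|x_k|\ge\Theta(\|\bar x\|)$ and $|q_k|\ge\sigma$, and $q_k$ has the sign of $x_k$. By the definition of the classes, $y_k$ has this sign too, and $|y_k|\ge\Theta(s)$. Thus $|q_k-y_k|-|q_k|=-|y_k|\le-\Theta(s)$, and \eqref{eq:descent} again gives the conclusion.
\end{proof}

Write $B(r)=\{x\in N:Q_d(x)\le r\}$ and $\Omega_t=\{x\in N:\|x\|\le t\}$.

\begin{lem}\label{lem:scales}
Given $t$ and $\sigma$, the following hold for all large $r$.
\begin{enumerate}
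\item[(i)] If $x\in\Omega_tB(r)$ and $y\in\Omega_\sigma$ lie in the same class of Lemma \ref{lem:descent}, then $\Omega_ty^{-1}x\subseteq B(r)$.
\item[(ii)] $\Omega_tB(r)$ is covered by $32^d$ sets $P$ satisfying $\Omega_tP^{-1}P\subseteq B(r)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If $\|x\|\ge\Phi$, apply Lemma \ref{lem:descent} with $v\in\Omega_t$ such that $vx\in B(r)$. Otherwise $\Omega_ty^{-1}x$ lies in a bounded set independent of $r$.

(ii) Let $\rho_k=r^{M^{k-d}}$, so $\rho_d=r$ and $\rho_{k-1}^M=\rho_k$. Every $x\in B(r)$ has $|x_k|\le\rho_k$ for all $k$. Conversely, if $r$ is large and $|x_k|\le\rho_k/4$ for all $k$, then $Q_k\le\rho_k/2$ by induction on $k$, so $x\in B(r)$. On points whose $i$-th coordinates are $O(\rho_i)$ we have $\omega_k=O(\rho_{k-1}^D)=o(\rho_k)$. Hence $\Omega_tB(r)\subseteq\prod[-2\rho_k,2\rho_k]$. Cut this box into $32^d$ boxes with sides $\rho_k/8$. For $x,y$ in one of them and $u\in\Omega_t$ we get $|(uy^{-1}x)_k|\le\rho_k/8+o(\rho_k)\le\rho_k/4$.
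\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
First suppose $G=G^0$, and write $G$ as an increasing union of finitely generated subgroups $G_n$. Set $r_0=1$. Choose $r_n\ge r_{n-1}+1$ so large that Lemma \ref{lem:scales} holds with $r=r_n$ for all integers $t\le n$, and with $\sigma$ such that $\Omega_nB(r_{n-1})\subseteq\Omega_\sigma$. Define
\[
F_n=G_n\cap\pi^{-1}B(r_n).
\]
These sets are finite, contain $1$, and increase to $G$.

Given $K$, choose an integer $t$ with $\pi K\subseteq\Omega_t$, and $m(K)\ge t$ with $K\subseteq G_{m(K)}$. Let $C=4^d32^d$, and let $n_i,h_i$ be as in Definition \ref{def:stable}. Then $x_i=\pi h_i\in\Omega_tB(r_{n_i})$. Label $i$ by the class of $x_i$ and by the number of a set $P$, from part (ii) at radius $r_{n_i}$, that contains $x_i$. Two indices $i<j$ have the same label. Using (ii) if $n_i=n_j$ and (i) if $n_i>n_j$, we get $\Omega_tx_j^{-1}x_i\subseteq B(r_{n_i})$. Also $Kh_j^{-1}h_i\subseteq G_{n_i}$. So $Kh_j^{-1}h_i\subseteq F_{n_i}$.

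In general, let $\{F_n\}$ be this sequence in $G^0$, and let $R\ni1$ be a set of representatives for $G/G^0$. We check that $\{RF_n\}$ is stably Besicovitch with constant $C|R|$. Given $K$, choose a thickening $K^0\subseteq G^0$ with $KR\subseteq RK^0$. Among $C|R|+1$ elements $h_i\in KRF_{n_i}$, some $C+1$ have the form $ah_i^0$, with the same $a\in R$ and $h_i^0\in K^0F_{n_i}$. If the indices are at least $m(K^0)$, then two of these satisfy
\[
Kh_j^{-1}h_i\subseteq RK^0(h_j^0)^{-1}h_i^0\subseteq RF_{n_i}.\qedhere
\]
\end{proof}

\subsection{Boundaries and a dense class of functions}

From now on $G$ is amenable and $\{F_n\}$ is stably Besicovitch with constant $C$. For a thickening $K$ and $V\subseteq G$ put
\[
\intr_KV=\{g:Kg\subseteq V\},\qquad\partial_KV=KV\setminus\intr_KV .
\]
Both operations commute with right translation. The next lemma and its use follow the scheme of \cite{H10} and \cite{Ja}, with Definition \ref{def:stable} replacing the dimension conditions used there.

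\begin{lem}\label{lem:conc}
Let $K=K_0\subseteq K_1\subseteq\cdots$ be thickenings and $W_1<W_2<\cdots$ finite intervals of integers, such that $n\ge m(K_{l-1})$ and $K^2F_n\subseteq K_l$ for all $n\in W_l$. For every $\eps,\delta>0$ there is an $L$ with the following property. Let $w$ be a finite measure on $G$ and $A$ a finite set. Suppose that for each $a\in A$ and $1\le l\le L$ there is an $n\in W_l$ with
\begin{equation}\label{eq:heavy}
w(\partial_KF_na)\ge\eps\,w(F_na).
\end{equation}
Then $w(A)\le\delta\,w(G)$.
\end{lem}
\begin{proof}
Choose integers $t>2C/(\eps\delta)$ and $J\ge2Ct/\delta$, and let $L=(J+1)^t$. Suppose that $w(G)=1$ and $w(A)>\delta$. For $0\le i\le t$ we construct decreasing sets $A_i$ and nested integer intervals $(p_i,q_i]$ of length $(J+1)^{t-i}$, starting from $A_0=A$ and $(0,L]$.

Given these for some $i<t$, cover $A_i$ by an incremental list $\cV_i$ of sets $F_na$ satisfying \eqref{eq:heavy}, with $a\in A_i$ and $n\in W_{q_i}$. Cut $(p_i,q_i]$ into $J+1$ equal intervals and discard the last. To each remaining interval $(p,q]$ attach the set
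\[
\bigcup_{V\in\cV_i}\big(\intr_{K_p}V\setminus\intr_{K_q}V\big).
\]
For fixed $V$ these shells are disjoint subsets of $V$, and $\sum_Vw(V)\le C$. So one of the $J$ attached sets has mass at most $C/J$. Remove it from $A_i$ to get $A_{i+1}$, and let $(p_{i+1},q_{i+1}]$ be its interval.

Throughout, $w(A_i)\ge\delta/2$. Hence
\[
\sum_{i<t}\sum_{V\in\cV_i}w(\partial_KV)\ge t\eps\delta/2>C,
\]
and some point $y$ lies in the $K$-boundaries of $C+1$ members of the concatenated list $\cV_0,\dots,\cV_{t-1}$. Along this list the indices $n$ are non-increasing and at least $m(K_{p_t})$. Apply Definition \ref{def:stable} with the thickening $K_{p_t}\supseteq K$. Among the $C+1$ members we find $V\in\cV_i$ and a later $F_na\in\cV_j$ such that $a\in\intr_{K_{p_t}}V$.

Since $\cV_i$ is incremental, $j>i$, and so $a\in A_{i+1}$. As $p_t\ge p_{i+1}$, we have $a\in\intr_{K_{p_{i+1}}}V$. The definition of $A_{i+1}$ then forces $a\in\intr_{K_{q_{i+1}}}V$. But $n\in W_{q_j}$ and $q_j\le q_{i+1}$, so
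\[
Ky\subseteq K^2F_na\subseteq K_{q_{i+1}}a\subseteq V .
\]
This contradicts $y\in\partial_KV$.
\end{proof}

Fix a non-singular action and $0<\psi\in L^1(\mu)$, and let $d\nu=\psi\,d\mu$. The operators $\widehat T^g$ preserve integrals and satisfy $\widehat T^a\widehat T^g=\widehat T^{ga}$. Consequently
\begin{equation}\label{eq:transfer}
S_{Fa}\varphi(x)=\frac{d\mu\circ T^a}{d\mu}(x)\,S_F\varphi(T^ax),\qquad\int S_F\varphi\,d\mu=|F|\int\varphi\,d\mu .
\end{equation}

\begin{prop}\label{prop:CO}
For every thickening $K$, $\ S_{\partial_KF_n}\psi/S_{F_n}\psi\to0$ a.e.
\end{prop}
\begin{proof}
Otherwise there is an $\eps>0$ such that, on a set of positive measure, the ratio is at least $\eps$ for infinitely many $n$. Choose $W_1,K_1,W_2,K_2,\dots$ in turn as in Lemma \ref{lem:conc}. By taking each $W_l$ long enough, we ensure that $\nu(B)>0$, where $B$ is the set of points having such an $n$ in every $W_l$.

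Given $\delta>0$, let $L$ be as in the lemma, and choose a non-empty finite $U$ with $|K_LU|\le2|U|$. For a.e.\ $x$, \eqref{eq:transfer} shows that the lemma applies to
\[
w(g)=1_{K_LU}(g)\,\widehat T^g\psi(x),\qquad A=\{a\in U:T^ax\in B\}.
\]
It gives $S_U(\psi1_B)\le\delta S_{K_LU}\psi$. Integrating, $\nu(B)\le2\delta\nu(X)$. Since $\delta$ is arbitrary, this is a contradiction.
\end{proof}

For $K=\{1,g,g^{-1}\}$ we have $F_n\triangle gF_n\subseteq\partial_KF_n$. Applying the proposition to the action on one point shows that $\{F_n\}$ is a F\o lner sequence. Moreover, if $\tau/\psi$ is bounded then
\[
R_{F_n}(\tau-\widehat T^g\tau,\psi)=\frac{S_{F_n}\tau-S_{gF_n}\tau}{S_{F_n}\psi}\to0\qquad\text{a.e.}
\]
So \eqref{eq:limit} holds for these coboundaries, whose integrals over invariant sets vanish. It holds trivially for $\varphi=b\psi$ with $b$ bounded and invariant. Together these functions span a dense subspace of $L^1(\mu)$. Indeed, a function $b\in L^\infty$ annihilating the coboundaries is invariant, and if it also annihilates $b\psi$ then $b=0$.

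\subsection{The maximal inequality}

It remains to run the standard argument from the Besicovitch property \cite{Be,Fe}. Let $0\le\varphi\in L^1$, $\lambda>0$ and
\[
B=\Big\{\max_{n\le n_0}R_{F_n}(\varphi,\psi)>\lambda\Big\}.
\]
Choose a non-empty finite $U$ with $|F_{n_0}U|\le2|U|$. For a.e.\ $x$, \eqref{eq:transfer} lets us cover $\{a\in U:T^ax\in B\}$ by an incremental list of sets $V=F_na$ with $n\le n_0$ and $S_V\varphi(x)>\lambda S_V\psi(x)$. Its multiplicity is at most $C$, so $S_U(\psi1_B)\le C\lambda^{-1}S_{F_{n_0}U}\varphi$. Integrating and letting $n_0\to\infty$ gives
\[
\nu\Big(\sup_nR_{F_n}(\varphi,\psi)>\lambda\Big)\le\frac{2C}\lambda\int\varphi\,d\mu .
\]
The map $\varphi\mapsto\mathbb E_\nu(\varphi/\psi\mid\mathcal I)$ is a contraction from $L^1(\mu)$ to $L^1(\nu)$. Hence the set of $\varphi$ satisfying \eqref{eq:limit} is closed in $L^1(\mu)$, and we have seen that it is dense. This proves Theorem \ref{thm:conv}, and with it Theorems \ref{thm:positive} and \ref{thm:main}.

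\section{A good sequence that is not Besicovitch}\label{sec:ex}

We prove Theorem \ref{thm:example} by removing from each of an increasing sequence of finite groups a set which left thickening cannot fill, but which carries little mass.

Let $H_1=\{1\}$. Given $H=H_{n-1}$, form the free product of $H$ with the free group on $g_1,\dots,g_n$, and let $A_n=\{g_ig_j^{-1}:i\ne j\}$. In this product:
\begin{enumerate}
\item[(i)] if $a,b\in A_n$, $e\in H$ and $aeb^{-1}\in H$, then $e=1$ and $a=b$;
\item[(ii)] $A_n\cap H=\emptyset$, and $g_i^{-1}\notin HA_n\cup A_nH$ for all $i$.
\end{enumerate}
These amount to finitely many inequations. The free product is residually finite, so they persist in a finite quotient $H_n$ into which $H$ embeds. Set
\[
G=\bigcup H_n,\qquad O_n=H_{n-1}A_n\cup A_nH_{n-1},\qquad F_n=H_n\setminus O_n\quad(n\ge2).
\]
Then $F_n$ is symmetric and $H_{n-1}\subseteq F_n\subseteq H_n$.

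Let $E$ be finite and non-empty, and take $n$ with $E\subseteq H_{n-1}$. Then $EF_n$ is disjoint from $H_{n-1}A_n$, so $g_j\notin EF_ng_i$ for $i\ne j$. By (ii), each of the $n$ sets $EF_ng_i$ contains $E$. Hence $\{EF_n\}$ is not Besicovitch.

Now fix an ergodic measure-preserving action on a non-atomic space. The sequence $\{H_n\}$ is stably Besicovitch with $C=1$, so the ratio ergodic theorem holds along it. Let $0<\mu(B)<\infty$ and $s_n=S_{H_n}1_B$. The function $s_n$ is $H_n$-invariant, and $s_n\uparrow\infty$ a.e., as in Lemma \ref{lem:mackey}. We claim that
\begin{equation}\label{eq:holes}
S_{O_n}1_B/s_n\to0\qquad\text{a.e.\ on }B.
\end{equation}

By (i), $A_nH_{n-1}$ meets each coset $H_{n-1}g$ at most once. So for $m<n$,
\[
S_{A_nH_{n-1}}1_B\le S_{H_n}(1_B/s_{n-1})\le S_{H_n}(1_B/s_m).
\]
After division by $s_n$, the right side converges to $\mu(B)^{-1}\int_Bs_m^{-1}\,d\mu$, which tends to $0$ with $m$.

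For the other part of $O_n$, fix $\eps>0$ and let
\[
B_n=\{x\in B:S_{H_{n-1}A_n}1_B\ge\eps s_n\},\qquad J_n=\{s_n\ge(1+\eps)s_{n-1}\}.
\]
By (ii), $B_n\subseteq J_n$, and $J_n$ is $H_{n-1}$-invariant. By (i), the sets $H_{n-1}A_ne$, $e\in H_{n-1}$, are disjoint subsets of $H_n$. It follows that $S_{H_{n-1}}1_{B_n}\le\eps^{-1}1_{J_n}$. Using invariance of $\mu$,
\[
\sum_n\mu(B_n)=\sum_n\int_B\frac{S_{H_{n-1}}1_{B_n}}{s_{n-1}}\,d\mu
\le\frac1\eps\int_B\sum_n\frac{1_{J_n}}{s_{n-1}}\,d\mu
\le\frac{\mu(B)}\eps\sum_{j\ge0}(1+\eps)^{-j}<\infty .
\]
Borel--Cantelli now gives \eqref{eq:holes}.

Finally let $\varphi\ge0$ and $\psi>0$ be integrable. Write $\varphi\le M1_B+\varphi'$ with $\varphi'=(\varphi-M1_B)^+$. By \eqref{eq:holes} and the ratio ergodic theorem along $\{H_n\}$,
\[
\limsup_n\frac{S_{O_n}\varphi}{S_{H_n}\psi}\le\frac{\int\varphi'}{\int\psi}\qquad\text{a.e.\ on }B.
\]
Letting $B\uparrow X$ and $M\to\infty$ shows that $S_{O_n}\varphi/S_{H_n}\psi\to0$ a.e. Thus $S_{F_n}\varphi/S_{H_n}\psi\to\int\varphi/\int\psi$, and by linearity this holds for all $\varphi\in L^1$. Dividing two such limits proves the ratio ergodic theorem along $\{F_n\}$. \qed

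\end{document}
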